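\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\mom}[2]{\langle #1\rangle_{#2}}
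\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\artanh}{artanh}

\title[Kolmogorov scaling with a spectrum-preserving noise]{Kolmogorov's 1941 scaling for the Navier--Stokes equations with a spectrum-preserving noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kolmogorov's theory predicts that a forced three-dimensional fluid holds energy $R^{-2/3}$ at wavenumbers comparable to $R$, for $1\ll R\ll\nu^{-3/4}$. We prove this law, up to logarithms and in the third moment of the velocity, for every stationary solution of the Navier--Stokes equations with a large-scale force and a noise that scrambles Fourier coefficients. The noise does not change the energy at any value of $|k|$, so the whole cascade is carried by the Euler nonlinearity. Its rate is the solution's own eddy turnover frequency, so no scaling exponent is prescribed. The main step is a nonlinear anomalous regularization estimate: the solutions are bounded in $C^s$ for all $s<1/3$, uniformly in the viscosity. The proof combines Galilean invariant correctors with an inequality for triads on the lattice.
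\end{abstract}

\maketitle

\section{Introduction}

Kolmogorov's theory of 1941~\cite{Kol41,Fri95} describes a three-dimensional fluid that is stirred at unit length scale, receives energy at unit rate, and has a small viscosity $\nu$. It predicts that energy crosses the intermediate scales with constant flux, and that in the stationary state
\begin{equation}\label{eq:K41}
\sum_{R\le |k|\le 2R}|\hat u_k|^2\approx R^{-2/3},\qquad 1\ll R\ll \nu^{-3/4}.
\end{equation}
This is the $k^{-5/3}$ law, summed over an annulus. For the randomly forced Navier--Stokes equations it is far out of reach. Even the statement that the energy is $o(\nu^{-1})$ is a hypothesis~\cite{BCPW19}.

Rowan~\cite{Row25} proved the counterpart of~\eqref{eq:K41} for a passive scalar in the Kraichnan model, on annuli and up to logarithms. He derived it from \emph{anomalous regularization}, a gain of regularity that is uniform in the diffusivity. That problem is linear, and its cascade is driven by a noise in which the turbulent scaling is already present. The question that motivates it is~\eqref{eq:K41}, where the fluid must build its own cascade and select its own exponent.

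We answer this question for a fluid with one modification. We keep the full nonlinearity, the Laplacian and a fixed large-scale force. We add a noise that randomizes the phases and directions of the Fourier coefficients, about once per eddy turnover time, without moving any energy between different values of $|k|$. We prove that every stationary solution has Kolmogorov's scaling down to the Kolmogorov length, up to logarithms. To our knowledge, this is the first such result for all stationary solutions of a three-dimensional incompressible fluid equation in which the Euler nonlinearity is the only mechanism of transfer between scales.

\subsection{The model}

Let $\T^3=(\R/2\pi\Z)^3$ carry its normalized measure. Let $H$ be the space of real, divergence-free, mean-zero fields in $L^2(\T^3)$, with norm $\|\cdot\|$ and Leray projection $\PP$. Fix finitely many $f_n\in H$ with Fourier support in $\{|k|\le2\}$ and $\frac12\sum_n\|f_n\|^2=1$. For $\nu\in(0,1]$ we study
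\begin{equation}\label{eq:NS}
du+\big(\PP(u\cdot\nabla u)-\nu\Delta u\big)\,dt=\sum_n f_n\,dW^n+(\text{scrambling noise}).
\end{equation}

A \emph{mode block} is the four-dimensional subspace of $H$ with Fourier support in a pair $\{k,-k\}$. An \emph{orbit block} is the subspace with Fourier support in an orbit $O$ of the group $\mathfrak G$ of the $48$ signed permutations of coordinates. The wavevectors of a block $V$ have a common length $r_V$. The noise moves the component $u_V$ along the sphere of $V$ on which it lies, by the isotropic Cauchy process. The generator of this process is
\[
\cD_V\Psi(u)=2\,\mathrm{p.v.}\!\int \frac{\Psi(u-u_V+\|u_V\|e)-\Psi(u)}{\big\|e-u_V/\|u_V\|\big\|^{\dim V}}\,de,
\]
where $de$ is the uniform probability on the unit sphere of $V$, and $\cD_V\Psi=0$ at $u_V=0$. Its semigroup is the Poisson kernel of the ball. Hence
\begin{equation}\label{eq:eigen}
\cD_V\Psi=-\ell\,\Psi
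\end{equation}
if $\Psi$ is a harmonic polynomial in $u_V$, homogeneous of degree $\ell$, times a function of $\|u_V\|$.

We now set the rates. Let $\Delta_i$, $i\ge0$, be Littlewood--Paley projections with symbols $\varphi_i(k)=\varphi(2^{-i}|k|)$, where $0\le\varphi\le1$ is supported in $[\frac12,2]$. For parameters $a,A,\Gamma$ and $r\ge\frac18$, put
\begin{gather}
L(r)=\Gamma+\log r,\qquad \alpha_i=2^i\|\Delta_iu\|,\qquad \beta_i=2^i\|\Delta_iu\|_{L^\infty},\notag\\
\Sigma(r)=1+\sum_{i\ge0}\frac{\alpha_i^2+L(2^i)^{-a}\beta_i^2}{(1+2^i/r)^{3/2}}.\label{eq:Sigma}
\end{gather}
Thus $\Sigma(r)$ measures the squared strain at wavenumbers up to $r$. The \emph{turnover frequency} $\omega(r)\ge1$ relaxes to the strain:
\begin{equation}\label{eq:omega}
\partial_t\omega(r)=\Sigma(r)-\omega(r)^2 .
\end{equation}
Mode blocks are scrambled at rate $\gamma_1=L^{2A}\omega$ and orbit blocks at rate $\gamma_2=L^A\omega$. The generator of $(u,\omega)$ is $\cL=\cA+\cV+\cF+\cS_1+\cS_2+\cR$, where
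\begin{gather*}
\cA\Psi=-D\Psi[\PP(u\cdot\nabla u)],\qquad \cV\Psi=\nu D\Psi[\Delta u],\qquad \cF\Psi=\tfrac12\sum_nD^2\Psi[f_n,f_n],\\
\cS_1=\sum_{\text{mode blocks}}\gamma_1(r_V)\cD_V,\qquad \cS_2=\sum_{\text{orbit blocks}}\gamma_2(r_V)\cD_V,
\end{gather*}
and $\cR$ is differentiation along~\eqref{eq:omega}. We write $\cS=\cS_1+\cS_2$.

A \emph{test function} depends on finitely many Fourier coefficients of $u$ and finitely many values $\omega(r)$. It is $C^2$ in the former and $C^1$ in the latter. It and these derivatives are bounded by a polynomial in $\|u\|$, uniformly in $\omega\ge1$.

\begin{definition}\label{def:sol}
A \emph{stationary solution} of~\eqref{eq:NS} is a stationary process $(u_t,\omega_t)_{t\in\R}$, with c\`adl\`ag Fourier coefficients, such that~\eqref{eq:omega} holds, $\E\|u\|_{C^{1/2}}^3+\E\|u\|^n<\infty$ for all $n$, and $\Psi(u_t,\omega_t)-\int_0^t\cL\Psi\,ds$ is a martingale for every test function $\Psi$.
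\end{definition}

The moment conditions are qualitative. No uniformity in $\nu$ is assumed.

\subsection{Results}

Fix $a$ sufficiently large, then $A$ sufficiently large, then $\Gamma$ sufficiently large. These three choices do not depend on $\nu$ or on the force.

\begin{theorem}[Anomalous regularization and dissipation]\label{thm:reg}
Stationary solutions exist for every $\nu\in(0,1]$. There is $b=b(a,A,\Gamma)$ such that, for every $\nu\in(0,1]$, every stationary solution satisfies
\begin{equation}\label{eq:reg}
\nu\,\E\|\nabla u\|^2=1\qquad\text{and}\qquad \E\|\Delta_ju\|_{L^\infty}^3\le L(2^j)^b\,2^{-j}\quad\text{for all }j\ge0.
\end{equation}
In particular $\E\|u\|_{C^s}^3$ is bounded uniformly in $\nu$ for every $s<\frac13$.
\end{theorem}

The energy therefore stays bounded while the dissipation stays equal to one, and the velocity has Onsager's regularity up to a logarithm. By Jensen's inequality, the mean of the left side of~\eqref{eq:K41} is at most $R^{-2/3}$ times a power of $L(R)$. The next theorem shows that~\eqref{eq:reg} is sharp throughout the inertial range. Write $\delta_yu=u(\cdot-y)-u$.

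\begin{theorem}[Kolmogorov spectrum on annuli]\label{thm:K41}
There is $b=b(a,A,\Gamma)$ with the following property. Let $\nu\in(0,1]$, let $u$ be any stationary solution, and let $R\ge1$ and $K=L(R)^b$ satisfy $KR^{4/3}\le\nu^{-1}$. Then
\begin{equation}\label{eq:spectrum}
K^{-1}R^{-2/3}\le\bigg(\E\Big[\Big(\sum_{R/K\le|k|\le KR}|\hat u_k|^2\Big)^{3/2}\Big]\bigg)^{2/3}\le KR^{-2/3}.
\end{equation}
Moreover, for every $p\in[2,\infty]$,
\begin{equation}\label{eq:structure}
K^{-1}R^{-1}\le\E\fint_{|y|\le1/R}\|\delta_yu\|_{L^p}^3\,dy\le KR^{-1},\qquad K^{-1}R^2\le\E\,\omega(R)^3\le KR^2.
\end{equation}
\end{theorem}

\begin{remark}[What the noise does not do]
The noise preserves $\sum_kw(|k|)|\hat u_k|^2$ pathwise for every weight $w$. Without the nonlinearity, the energy would stay in the forced shells and be of order $\nu^{-1}$. The noise does not favor a direction for the cascade, since $\cS$ commutes with $u\mapsto-u$, which reverses the flux. The rule~\eqref{eq:omega} does not contain Kolmogorov's exponent either. Apart from the logarithms and the constant $1$ in~\eqref{eq:Sigma}, it respects both scaling symmetries of the Euler equations. The power $3/2$ in~\eqref{eq:Sigma} only localizes the strain in frequency. That the turnover frequency scales like $R^{2/3}$ is a conclusion of~\eqref{eq:structure}.
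\end{remark}

\begin{remark}[Limitations]
The theorems concern~\eqref{eq:NS} and say nothing about the equations without scrambling. The upper bound in~\eqref{eq:spectrum} passes to the mean energy, but we prove the lower bound only for the moment of order $3/2$. This is the moment which, by Landau's remark~\cite[Chapter 6]{Fri95}, is insensitive to fluctuations of the flux in time. We do not rule out such fluctuations. We do not prove uniqueness of the stationary solution, and we do not optimize the logarithms.
\end{remark}

\subsection{Notation}

We write $L_j,\omega_j,\Sigma_j$ for the values at $r=2^j$. A radial function evaluated at a vector is evaluated at its length. We put $\mom{X}{p}=(\E|X|^p)^{1/p}$ and
\[
\Theta(r)=\gamma_1(r)+\gamma_2(r)+\nu r^2,\qquad \sigma(r)^2=\sum_k\min(|k|,r)^2|\hat u_k|^2,\qquad Z_j=\omega_j+\sigma_j+\sum_{i\le j+5}\beta_i,
\]
with $\Theta_j=\Theta(2^j)$, $\sigma_j=\sigma(2^j)$, and $Z_j=0$ for $j<0$. Note that $\sigma_j^2\le C\Sigma_j$. The constants $c,C$, including those in exponents, are absolute: they do not depend on $a,A,\Gamma$ when these are chosen in the stated order. The constant $C_*$ may depend on $a,A,\Gamma$. Neither depends on $\nu$ or on the solution. Since $\Gamma$ is chosen last,
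\begin{equation}\label{eq:slow}
(L_i/L_j)^{\pm3A}\le2^{|i-j|/100}\qquad\text{for all }i,j\ge0.
\end{equation}

\section{Discussion and previous results}

\subsection{Anomalous regularization}

Anomalous regularization in the Kraichnan model was proved on $\R^d$ in~\cite{GGM24,DGP25} and on the torus in~\cite{Row25}. It has since been studied for two-dimensional active scalars with rough transport noise~\cite{GLP26,LT26}. In these works the gain of regularity comes from the noise, and the nonlinearity, when present, is a term to be controlled. Here the roles are exchanged. For passive scalars in velocity fields that are correlated in time, see~\cite{AV25,BSW26,DL26,FM26}. In those papers the multiscale structure of the velocity is part of the construction.

Our passage from a sharp upper bound to a lower bound on annuli is that of~\cite{Row25}. It rests on the commutator estimate of~\cite{CET94}.

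\subsection{Nonlinear cascades}

Two-sided spectral laws are known for the stochastic Burgers equation (see~\cite{Kuk21}), and Kolmogorov's exponent is known for a dyadic model~\cite{CF09}. For the Navier--Stokes equations, the four-fifths law follows from a weak form of anomalous dissipation~\cite{BCPW19}. Particular solutions with anomalous dissipation have been constructed with forces that depend on the viscosity~\cite{BD23,CP25}. Our force is fixed and smooth, and our estimates apply to every stationary solution.

\subsection{Conservative noise and closures}

Adding a noise that respects the conservation laws is a standard way to make nonequilibrium problems accessible~\cite{OVY93,BOS10}. Staffilani and Tran~\cite{ST21} use phase noise to derive a wave kinetic equation, and their setting is the closest to ours in spirit. Derivations of kinetic equations, with or without noise~\cite{ST21,DH23,GH24}, describe a limit over a bounded number of kinetic times. We take no limit. We work in the stationary state and treat all scales at once.

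The mean transfer that appears in our proof is a lattice version of Orszag's eddy-damped quasi-normal Markovian closure~\cite{Ors70}. Setting the damping by the local strain goes back to~\cite{PLAB75}. Equation~\eqref{eq:omega} has the form of the frequency equation in the $k$--$\omega$ model~\cite{Kol42,Wil88}. Our correctors are perturbed test functions in the sense of~\cite{PSV77}. The obstruction that sweeping by large eddies poses to Eulerian expansions was identified by Kraichnan~\cite{Kra64}. We remove it with material derivative estimates of the kind used in~\cite{Ise23}. The reduction of a triad to a planar flow carrying a passive scalar is explained in~\cite{Mof14}.

\section{Overview of the argument}

If the energy near wavenumber $R$ is $E_R$ and the phases decorrelate at rate $\gamma$, second order perturbation theory gives a flux $R^2E_R^2/\gamma$. With $\gamma\approx RE_R^{1/2}$, unit flux means $E_R\approx R^{-2/3}$. We turn this into a proof by testing the stationary state against one bounded weight,
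\[
F=\tfrac12\sum_kw_k|\hat u_k|^2,\qquad w_k=-1/L(k).
\]
The energy balance bounds the mean of the cubic form $T=\cA F$ by $1$. We solve $(\cS+\cV)G=-T$ and replace $T$ by the quartic form $\cA G$. We then replace $\cA G$ by its average over the noise. There are three difficulties.

First, the errors involve higher norms of $u$, so the usual hierarchy of moments appears. It is closed by~\eqref{eq:omega}: when a coherent structure grows, $\omega$ grows as fast. In Section~\ref{s:flat} we deduce that the maximal strain exceeds $\omega$ only by logarithms.

Second, large eddies sweep small ones at rate $R$, which is much faster than the noise. All our correctors are built from translation invariant integrals of velocity gradients with smooth symbols, so sweeping cancels from their derivatives. This is the reason for using the Cauchy process. By~\eqref{eq:eigen} its eigenvalues add over the factors of a monomial, even when factors repeat, so inverting the noise preserves smoothness of symbols. These steps are carried out in Section~\ref{s:reg}.

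Third, the averaged transfer must have a sign. Individual triads can send energy in either direction, and the noise enforces only cubic symmetry. For $p,q\in\Z^3\setminus\{0\}$ making an angle $\phi$, put
\begin{equation}\label{eq:kappa}
\kappa(p,q)=\frac{\sin^2\phi}{16}\sum_{k=p\pm q}\frac{J(k,p,q)}{\Theta(k)+\Theta(p)+\Theta(q)},
\end{equation}
with $\kappa=0$ if $p,q$ are collinear, where
\begin{align*}
J(k,p,q)={}&\frac{|p|^2-|q|^2}{|k|^2}\Big[(|p|^2-|q|^2)w_k+(|q|^2-|k|^2)w_p+(|k|^2-|p|^2)w_q\Big]\\
&+|p|^2(w_k-w_p)+|q|^2(w_k-w_q).
\end{align*}
The following inequality is proved in Section~\ref{s:triad}.

\begin{proposition}[Triad inequality]\label{prop:triad}
Let $\Theta>0$ be any nondecreasing function with $\Theta(r)/r^2$ nonincreasing, and let $\Gamma\ge324$. Then for all $p,q\in\Z^3$ with $1\le|q|\le|p|$,
\[
\frac1{48}\sum_{g\in\mathfrak G}\kappa(p,gq)\ge\frac{c\,|q|^2}{L(p)^2\,\Theta(p)}.
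\]
\end{proposition}

The lower bounds are proved in Section~\ref{s:lower} and existence in Section~\ref{s:exist}. Until then, $(u,\omega)$ is a fixed stationary solution. We repeatedly use that $\E\cL\Psi=0$ for test functions.

\section{The turnover frequency controls the strain}\label{s:flat}

\begin{lemma}\label{lem:profile}
We have $\E\omega(r)^3=\E\,\omega(r)\Sigma(r)\le\E\Sigma(r)^{3/2}<\infty$. Almost surely,
\[
0\le r\partial_r\omega\le\tfrac32\omega,\qquad |(r\partial_r)^n\omega|\le C_n\omega,\qquad 0\le r\partial_r\Theta\le2\Theta,\qquad|(r\partial_r)^n\Theta|\le C_n\Theta.
\]
\end{lemma}

\begin{proof}
We have $\Sigma(r)\le1+Cr\|u\|_{C^{1/2}}^2$ and $\partial_t\omega^2=2\omega\Sigma-2\omega^3\le\frac43(\Sigma^{3/2}-\omega^3)$. The ergodic theorem gives $\E\omega^3\le\E\Sigma^{3/2}$. Then $\partial_t\omega^2$ is integrable, so it has mean zero.

Two solutions of~\eqref{eq:omega} that are at least $1$ approach each other at rate at least $2$. So $\omega$ is the increasing limit, as $t_0\to-\infty$, of the solutions equal to $1$ at time $t_0$. It suffices to prove the bounds for these. Write $\partial=r\partial_r$ and $h_n=\partial^n\omega/\omega$. Then
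\[
\partial_th_n=\frac\Sigma\omega\Big(\frac{\partial^n\Sigma}{\Sigma}-h_n\Big)-\omega\Big(h_n+\sum_{0<l<n}\binom nlh_lh_{n-l}\Big),\qquad h_n(t_0)=0.
\]
Since $0\le\partial\Sigma\le\frac32\Sigma$, the interval $[0,\frac32]$ is invariant for $h_1$. Since $|\partial^n\Sigma|\le C_n\Sigma$, each $h_n$ is bounded by induction. The bounds on $\Theta$ follow because $L\ge4A$.
\end{proof}

An \emph{atom at scale $i$} is a scalar field $v=v(u)=2^i\chi(2^{-i}D)u_l$, where $u_l$ is a component of $u$ and $\chi$ is smooth and supported in $\{\frac14\le|\xi|\le4\}$. Bounds for atoms carry an implicit factor $\|\chi\|_{C^{10}}$. For example, $\|v\|_{L^\infty}\le C\sum_{|i'-i|\le2}\beta_{i'}$. For $u'\in H$ put
\[
\cB_v(u',u)=u'\cdot\nabla v(u)-v\big(\PP(u'\cdot\nabla u)\big).
\]
Then $\cB_v(u,u)=\cA v+u\cdot\nabla v$ is the material derivative of $v$.

\begin{lemma}\label{lem:comm}
For an atom at scale $i$,
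\[
\|\cB_v(u',u)\|_{L^1}\le C\sigma_i(u')\sigma_i(u),\qquad \|\cB_v(u,u)\|_{L^\infty}\le CL_i^{a+1}\Sigma_i.
\]
If $\rho$ is smooth, radial and supported in $\{|\xi|\le2\}$, with $\rho(0)=1$, then
\begin{equation}\label{eq:CET}
\big|\cA\|\rho(2^{-j}D)u\|^2\big|\le C4^{-j}\sigma_j^2\sum_{i\le j+2}\beta_i .
\end{equation}
\end{lemma}

\begin{proof}
Write $v=h*u_l$. Let $h'$ be the kernel of $h*\partial_l\Delta^{-1}$. Since both fields are divergence-free,
\[
\cB_v(u',u)=-\int_{\R^3}\nabla h(y)\cdot\delta_yu'\;\delta_yu_l\,dy+\int_{\R^3}\nabla^2h'(y):\delta_yu'\otimes\delta_yu\,dy.
\]
Both kernels have integral at most $C4^i$ against $(1+2^i|y|)^2$. Moreover
\[
\|\delta_yu\|\le C(2^{-i}+|y|)\sigma_i,\qquad\|\delta_yu\|_{L^\infty}\le C(2^{-i}+|y|)\sum_{i'}\min(1,2^{i-i'})\beta_{i'}.
\]
By Cauchy--Schwarz and~\eqref{eq:slow}, the square of the last sum is at most $CL_i^{a+1}\Sigma_i$. This gives the first two bounds.

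The last is the estimate of~\cite{CET94}. With a bar for the filter $\rho(2^{-j}D)$, the left side of~\eqref{eq:CET} equals $2|\int\nabla\bar u:(\overline{u\otimes u}-\bar u\otimes\bar u)|$. The bracket is quadratic in the increments of $u$, so its $L^1$ norm is at most $C4^{-j}\sigma_j^2$.
\end{proof}

The right side of~\eqref{eq:CET} is at most
\begin{equation}\label{eq:fluxvanish}
C2^{-j/4}\|u\|_{C^{1/2}}^{5/2}\|u\|^{1/2}.
\end{equation}
Take $0\le\rho\le1$ equal to $1$ on the unit ball. Testing with $\frac12\|\rho(2^{-j}D)u\|^2$ gives, for $j\ge1$,
\begin{equation}\label{eq:balance}
1=\nu\E\|\nabla\rho(2^{-j}D)u\|^2-\tfrac12\E\,\cA\|\rho(2^{-j}D)u\|^2.
\end{equation}
Letting $j\to\infty$ gives $\nu\E\|\nabla u\|^2=1$.

\begin{proposition}\label{prop:flat}
For $3\le n\le20$ and all $j\ge0$, we have $\E[\omega_j^{3-n}Z_j^n]\le L_j^C\,\E\omega_j^3$.
\end{proposition}

\begin{proof}
Since $Z_j\ge\omega_j$, we may take $n=20$. Put $x_j=\E[\omega_j^{3-n}Z_j^n]/\E\omega_j^3\ge1$. By Bernstein's inequality, $x_j$ grows at most exponentially in $j$, with constants depending on the solution. In the first two steps we drop the index $j$ and write $X=\sigma/\omega$.

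\emph{Step 1: the mean square strain.} Choose $\rho$ as in Lemma~\ref{lem:comm} with $1-\rho^2$ comparable to $\min(1,|\xi|^2)$. Then $\tilde\sigma^2=4^j(\|u\|^2-\|\rho(2^{-j}D)u\|^2)$ is comparable to $\sigma^2$. For $\Psi=\omega^{4-n}\tilde\sigma^{n-2}$ we have $\cS\Psi=0$ and $\cV\Psi\le0$. By~\eqref{eq:CET} and $\Sigma\ge c\sigma^2$,
\[
\cA\Psi\le CZ\omega^2X^{n-2},\qquad \cF\Psi\le CX^{n-4},\qquad\cR\Psi\le-c\,\omega^3X^n+C\omega^3X^{n-2}.
\]
To obtain a test function, replace $\|u\|^2$ by the filtered energy in~\eqref{eq:balance} at a high frequency. By~\eqref{eq:fluxvanish}, the extra flux term has mean tending to zero as this frequency increases. The inequalities of Young and Cauchy--Schwarz now give
\begin{equation}\label{eq:X}
\E\,\omega^3X^n\le C\,\E\,\omega^3(Z/\omega)^{n/2}\le Cx_j^{1/2}\,\E\omega^3.
\end{equation}

\emph{Step 2: the maximal strain.} Split $\varphi(|\xi|)$ into finitely many smooth, real, even pieces $\chi$, each supported within distance $h$ of two points $\pm\xi_0$. Let $v$ be a corresponding atom at scale $j$, and let $\Theta_0=\Theta(2^j\xi_0)$. By Lemma~\ref{lem:profile}, near the support of $\chi$ the multiplier $\Theta(2^j\xi)/\Theta_0-1$ agrees with one whose kernel has $L^1$ norm at most $Ch$. We fix an absolute $h$ so small that
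\begin{equation}\label{eq:contract}
\|\Theta(D)v-\Theta_0v\|_{L^p}\le\tfrac12\Theta_0\|v\|_{L^p}\qquad\text{for all }p.
\end{equation}
Take $p=L_j$, so that $\|v\|_{L^\infty}\le C\|v\|_{L^p}$. Put $Y=\|v\|_{L^p}/\omega$ and $\Psi=\omega^2Y^n$.

By~\eqref{eq:eigen} for linear functions, the jumps of $u_V$ have drift $-u_V$ and second moment $2\|u_V\|^2$. Taylor's formula therefore gives
\[
|\cD_V\Psi+D\Psi[u_V]|\le\|u_V\|^2\sup\|D_V^2\Psi\|,
\]
with the supremum over the ball of radius $\|u_V\|$ in $V$. The Hessian of $\|v\|_{L^p}^n$ in a direction $v'$ is at most $Cp\|v\|_{L^p}^{n-2}\|v'\|_{L^p}^2$. Blocks have bounded dimension, so $\|v(e)\|_{L^\infty}\le C2^j\|e\|$ for $e\in V$. Also $\sum_V4^j\|u_V\|^2\le C\sigma^2$, the sum being over the blocks on which $v$ depends. Together with~\eqref{eq:contract}, this yields
\[
(\cS+\cV)\Psi\le L^{2A}\omega^3\big(-cY^n+CL(Y+X)^{n-2}X^2\big)\le L^{2A}\omega^3\big(-cY^n+CL^{n/2}X^n\big).
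\]
Similarly $\cF\Psi\le CLY^{n-2}$. Transport preserves $L^p$ norms, so Lemma~\ref{lem:comm} gives
\[
(\cA+\cR)\Psi\le\omega\Sigma\big(CL^{a+1}Y^{n-1}-(n-2)Y^n\big)+n\omega^3Y^n\le CL^{n(a+1)}\omega\Sigma+n\omega^3Y^n.
\]
This is where the hierarchy closes, because $\E\omega\Sigma=\E\omega^3$. Since $2A\ge n(a+1)$, we obtain $\E\omega^3Y^n\le CL^{n/2}\E\omega^3(1+X^n)$. Summing over the pieces and using~\eqref{eq:X},
\begin{equation}\label{eq:Y}
\E[\omega_j^{3-n}\beta_j^n]\le CL_j^{n/2}x_j^{1/2}\,\E\omega_j^3.
\end{equation}

\emph{Step 3: iteration.} For $i\le j+5$ we have $\omega_i\le C\omega_j$. Hence~\eqref{eq:X} and~\eqref{eq:Y} show that $\bar x_j=\max_{i\le j}x_i$ satisfies $\bar x_j\le L_j^C\bar x_{j+5}^{1/2}$. We iterate this inequality. Since $\bar x_{j+5l}^{2^{-l}}\to1$ as $l\to\infty$, we get $\bar x_j\le\prod_{l\ge0}L_{j+5l}^{C2^{-l}}\le L_j^C$.
\end{proof}

\section{Anomalous regularization}\label{s:reg}

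Define
\[
\Lambda_j=L_j^{-2A}4^{-j},\qquad \cE=\sup_{j\ge0}L_j^{-2}\Lambda_j\,\E\Sigma_j^{3/2},\qquad U_j^3=\cE L_j^2/\Lambda_j.
\]
The quantity $\cE$ is finite, because $\Sigma_j\le1+C2^j\|u\|^2_{C^{1/2}}$. Our goal is $\cE\le C_*$. By Lemma~\ref{lem:profile} and Proposition~\ref{prop:flat},
\begin{equation}\label{eq:moments}
\mom{\Sigma_j}{3/2}\le U_j^2,\qquad\mom{\omega_j}{3}\le U_j,\qquad\E[\omega_j^{3-n}Z_j^n]\le L_j^CU_j^3\quad(3\le n\le20).
\end{equation}
We call a number depending on $j$ \emph{negligible} if its absolute value is at most $CL_j^{-4}\Lambda_jU_j^3=CL_j^{-2}\cE$. Negligible terms sum to at most $C\cE/\Gamma$.

At scale $j$ we write $m=\lceil a\log_2L_j\rceil$, $M=2^m$ and $j^*=j+m+10$. For $|i-j|\le m+20$, the powers $L_i^{3A}$ and $L_j^{3A}$ are comparable, and $\omega_i/\omega_j$ lies between $M^{-C}$ and $M^C$. So~\eqref{eq:moments} remains true with $Z_{j^*}$ in place of $Z_j$ and $M^C$ in place of $L_j^C$. We will gain factors $L_j^{C-a/7}$ and $M^CL_j^{-A/2}$. Both are at most $L_j^{-4}$ by the choice of $a$ and $A$.

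\subsection{Galilean invariant forms}

A \emph{symbol} of order $n\le5$ is a smooth function $\psi(k_1,\dots,k_n)$ on $\{|k_l|\ge\frac18\}$ with values in the $n$-linear forms on $\C^3$. Its size is
\[
[\psi]=\sup_{|\lambda|\le200}\ \sup_{k_1,\dots,k_n}|\partial_{k_1}^{\lambda_1}\cdots\partial_{k_n}^{\lambda_n}\psi|\prod_l|k_l|^{|\lambda_l|-1}.
\]
Given a partition of $\{1,\dots,n\}$ into groups, the associated \emph{form} is
\[
\Phi(u)=\sum\psi(k_1,\dots,k_n)[\hat u_{k_1},\dots,\hat u_{k_n}],
\]
summed over the nonzero lattice vectors that add to zero within each group. Symbols may depend on $\omega$, which is held fixed when $\cA$, $\cV$, $\cF$ or $\cS$ acts.

\begin{lemma}\label{lem:forms}
If $\psi$ vanishes unless all $|k_l|\le2^{j+2}$, then
\[
|\Phi|\le CL_j^5[\psi]Z_j^n,\qquad|\cA\Phi|+|\cF\Phi|\le CL_j^5[\psi]Z_j^{n+1}.
\]
\end{lemma}

\begin{proof}
Multiply $\psi$ by $\prod_l\varphi_{i_l}(k_l)$. This gives at most $CL_j^5$ pieces. Rescale each piece by $k_l=2^{i_l}\xi_l$ and apply Fourier inversion in $\xi$. The piece becomes a superposition of products, over the groups, of integrals $\int\prod_lv_l\,dx$, where $v_l$ is an atom at scale $i_l$. The total weight, including the $C^{10}$ norms of the atoms, is at most $C[\psi]$.

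The first bound follows from $\|v_l\|_{L^\infty}\le CZ_j$. So does the bound on $\cF\Phi$, since $Z_j\ge1$. Because $\int u\cdot\nabla\prod_lv_l\,dx=0$, we have
\begin{equation}\label{eq:leibniz}
\cA\int\prod_lv_l\,dx=\sum_l\int\cB_{v_l}(u,u)\prod_{l'\ne l}v_{l'}\,dx.
\end{equation}
The $L^1$ bound of Lemma~\ref{lem:comm} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:avg}
Let the test function $\Phi$ be a form of order $n$ whose symbol vanishes unless all $|k_l|\le2^{j^*}$. Suppose that
\begin{equation}\label{eq:admissible}
[\psi]+\frac{\omega_j}{\Sigma_j+\omega_j^2}[\cR\psi]\le M^CL_j^{-A}\Lambda_j\,\omega_j^{2-n}.
\end{equation}
Then $\E(\cS+\cV)\Phi$ is negligible.
\end{lemma}

\begin{proof}
We have $\E(\cS+\cV)\Phi=-\E(\cA+\cF+\cR)\Phi$. By Lemma~\ref{lem:forms}, its size is at most
\[
M^CL_j^{-A}\Lambda_j\,\E\big[\omega_j^{2-n}Z_{j^*}^{n+1}+(\Sigma_j+\omega_j^2)\,\omega_j^{1-n}Z_{j^*}^n\big].
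\]
By H\"older's inequality and~\eqref{eq:moments}, the expectation is at most $M^CU_j^3$.
\end{proof}

In each application below, the symbol is a rational expression in the rates and in $\omega$. Condition~\eqref{eq:admissible} then follows from its size, from Lemma~\ref{lem:profile}, and from $|(r\partial_r)^n\cR\omega|\le C_n(\Sigma+\omega^2)$.

We also record a consequence of~\eqref{eq:eigen}. If no two of $k_1,\dots,k_n$ are opposite, a monomial in $\hat u_{k_1},\dots,\hat u_{k_n}$ is harmonic on every block. Hence
\begin{equation}\label{eq:additive}
\text{it is an eigenfunction of }\cS+\cV\text{ with eigenvalue }-\textstyle\sum_l\Theta(k_l).
\end{equation}

\subsection{The first corrector}

Formally,
\[
T=\cA F=-\frac i2\sum_{k_1+k_2+k_3=0}(w_{k_3}-w_{k_2})(\hat u_{k_1}\cdot k_2)(\hat u_{k_2}\cdot\hat u_{k_3}).
\]
Insert $\prod_l\varphi_{i_l}(k_l)$, and let $T_j$ be the sum of the pieces with $\max_li_l=j$. In a nonzero piece, two indices are at least $j-2$. If $i_1<j-10$, we write $w_{k_1+k_2}$ for $w_{k_3}$. If $i_3<j-10$, we write $-\hat u_{k_1}\cdot k_3$ for $\hat u_{k_1}\cdot k_2$. In every case the symbol gains a factor of the smallest wavenumber. So $T_j$ is a form with a symbol $t_j$ satisfying $[t_j]\le C4^{-j}$.

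The same bound holds uniformly for the truncated weights $w_k\rho(2^{-N}k)$, with $\rho$ as in~\eqref{eq:balance}. For these weights $\cS F=0$, $\cV F\ge0$ and $\cF F\ge-1$. By Lemma~\ref{lem:forms} and Proposition~\ref{prop:flat}, $\E|T_j|\le L_j^C4^{-j}\E\Sigma_j^{3/2}$, which is summable. Letting $N\to\infty$ gives
\begin{equation}\label{eq:budget}
\sum_j\E T_j\le1.
\end{equation}

Put $\theta=(\Theta(k_1)+\Theta(k_2)+\Theta(k_3))^{-1}$. Let $G_j$ be the form with symbol $\theta t_j$, and let $Q_j=\cA G_j$. Then $[\theta t_j]\le C\Lambda_j/\omega_j$. By~\eqref{eq:additive}, $(\cS+\cV)G_j=-T_j$, and therefore
\begin{equation}\label{eq:first}
\E T_j=\E Q_j+\E\cF G_j+\E\cR G_j.
\end{equation}
The term $\cF G_j$ vanishes for $j>5$ and is at most $C\|u\|$ otherwise. Hence
\begin{equation}\label{eq:forcing}
\sum_j\E|\cF G_j|\le CU_0\le C_*+\cE/\Gamma.
\end{equation}

\begin{lemma}\label{lem:R}
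$\E\cR G_j$ is negligible.
\end{lemma}

\begin{proof}
The symbol of $\cR G_j$ is
\[
-\theta^2t_j\sum_l\big(L(k_l)^{2A}+L(k_l)^A\big)\big(\Sigma(k_l)-\omega(k_l)^2\big).
\]
Let $\Sigma'$ be the part of~\eqref{eq:Sigma} made of all the terms $\beta_i^2$ and the terms $\alpha_i^2$ with $i>j+m$. By~\eqref{eq:moments} and~\eqref{eq:slow},
\begin{equation}\label{eq:far}
\mom{\Sigma'(2^j)}{3/2}\le C\sum_{i>j+m}2^{\frac32(j-i)}U_i^2+\sum_i\min\big(1,2^{\frac32(j-i)}\big)L_i^{C-a}U_i^2\le L_j^{C-a/7}U_j^2.
\end{equation}
By Lemma~\ref{lem:forms}, $\Sigma'$ contributes at most $CL_j^5\Lambda_j\Sigma'(2^j)\,\omega_j^{-2}Z_j^3$ to $\cR G_j$. The mean of this is negligible by H\"older's inequality, \eqref{eq:far} and~\eqref{eq:moments}.

The terms $1-\omega(k_l)^2$ give a cubic form of size $C\Lambda_j$. The terms $\alpha_i^2$ with $i\le j+m$ give a form of order five, with groups $\{1,2,3\}$ and $\{4,5\}$, of size $C\Lambda_j\omega_j^{-2}$. Its dependence on $k_4=-k_5$ is through the energies of orbit blocks, which the noise preserves. So these two forms are sums of eigenfunctions of $\cS+\cV$, with eigenvalues $-\theta^{-1}$ and $-\theta^{-1}-2\nu|k_4|^2$ respectively. Dividing the symbols by these eigenvalues gains a factor $CL_j^{-2A}\omega_j^{-1}$. Lemma~\ref{lem:avg} applies to the resulting forms and gives the claim.
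\end{proof}

\subsection{Local equilibrium}

Let $\Pi$ denote the average over independent uniform rotations of all the orbit blocks of $u$, with $\omega$ fixed.

\begin{lemma}\label{lem:equil}
$\E Q_j-\E\Pi Q_j$ is negligible.
\end{lemma}

\begin{proof}
\emph{Step 1: removing distant frequencies.} Let $G_j^\loc$ consist of the pieces of $G_j$ with all $i_l\ge j-m$. Let $P_j=\sum_{|i-j|\le m+6}\Delta_i$, and put $Q^\loc(u)=(\cA G_j^\loc)(P_ju)$. We compare $Q_j$ with $Q^\loc$ using~\eqref{eq:leibniz}.

Each term of $G_j-G_j^\loc$ contains an atom at scale at most $j-m+1$. That atom is bounded by $CZ_{j-m}$, and its material derivative by $CZ_{j-m}^2$ in $L^1$. The atoms of $G_j^\loc$ are unchanged by $P_j$. For them, Lemma~\ref{lem:comm} gives
\[
\|\cB_v(u,u)-\cB_v(P_ju,P_ju)\|_{L^1}\le C\sigma_j(u)\,\sigma_j(u-P_ju)\le CZ_j\tau_j,\qquad\tau_j=Z_{j-m}+M^{-1}Z_{j+m}.
\]
Hence
\begin{equation}\label{eq:tail}
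|Q_j-Q^\loc|\le L_j^C\Lambda_j\,\omega_j^{-1}Z_j^3\tau_j.
\end{equation}
Under $\Pi$, the vector $\Delta_iu(x)$ is a sum of independent symmetric vectors, each bounded by $C$ times the norm of its block. Khinchin's inequality in $L^p$ with $p=L_i$, followed by Bernstein's inequality, gives $\Pi\beta_i^4\le CL_i^2\sigma_i^4$. So $\Pi Z_i^4\le L_i^CZ_i^4$, and $\Pi(Q_j-Q^\loc)$ also satisfies~\eqref{eq:tail}.

By~\eqref{eq:moments}, $\mom{\tau_j}{3}\le L_j^CM^{-1/3}U_j$. So the mean of the right side of~\eqref{eq:tail} is negligible, and it remains to treat $Q^\loc$.

The form $Q^\loc$ has order four and a single group. Its symbol $\psi$ is obtained by inserting $-\PP(P_ju\cdot\nabla P_ju)$ into one slot of $G_j^\loc$ and symmetrizing. All four wavenumbers, and the wavenumber of that slot, are within a factor $CM$ of $2^j$. Hence $[\psi]\le M^C\Lambda_j/\omega_j$. Each term contains a factor $\hat u_{k_l}\cdot k_{l'}$, so $\psi$ vanishes on divergence-free coefficients when the wavevectors are collinear. Finally, $Q^\loc$ is invariant under $\mathfrak G$.

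\emph{Step 2: phases.} The terms of $Q^\loc$ in which two wavevectors are opposite add up to
\[
Q^{\rm pair}=3\sum_{p,q}\psi(p,-p,q,-q)[\hat u_p,\hat u_{-p},\hat u_q,\hat u_{-q}].
\]
Nothing is counted twice, because the terms with $q=\pm p$ vanish. The monomials of $Q^\loc-Q^{\rm pair}$ satisfy~\eqref{eq:additive}, and they are annihilated by $\Pi$. Let $\Phi$ be the form with symbol $\psi/\sum_l\Theta(k_l)$, minus its paired part. Then $\Phi$ is a difference of two forms satisfying~\eqref{eq:admissible}, and $(\cS+\cV)\Phi=-(Q^\loc-Q^{\rm pair})$. So $\E(Q^\loc-Q^{\rm pair})$ is negligible.

\emph{Step 3: polarizations.} Write $\hat u_p\otimes\hat u_{-p}=\frac12|\hat u_p|^2\pi_p+h_p$, where $\pi_p$ is the projection onto $p^\perp$. The entries of $h_p$ are harmonic of degree two on the mode block of $p$. This splits $Q^{\rm pair}$ into
\[
Q^0=\sum_{p,q}\kappa^\loc(p,q)|\hat u_p|^2|\hat u_q|^2
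\]
and three forms that contain $h_p$, $h_q$ or both. These three are annihilated by $\Pi$. Their terms are eigenfunctions of $\cS_1+\cV$. The eigenvalue is $-2\nu(|p|^2+|q|^2)$, minus $2\gamma_1(p)$ if $h_p$ is present, minus $2\gamma_1(q)$ if $h_q$ is present.

Dividing by these eigenvalues gives forms $\Phi$ of size $M^CL_j^{-2A}\Lambda_j\omega_j^{-2}$, to which Lemma~\ref{lem:avg} applies. Each of their terms involves at most two orbit blocks, of bounded dimension, on which $\gamma_2\le M^CL_j^A\omega_j$. Hence
\[
|\cS_2\Phi|\le M^CL_j^{-A}\Lambda_j\,\sigma_{j^*}^4/\omega_j,
\]
which has negligible mean. So $\E(Q^{\rm pair}-Q^0)$ is negligible.

\emph{Step 4: directions.} The kernel $\kappa^\loc$ is symmetric, even in each variable, and invariant under the simultaneous action of $\mathfrak G$. Write
\[
\kappa^\loc=\bar\kappa+\kappa',\qquad\bar\kappa(p,q)=\frac1{48}\sum_g\kappa^\loc(p,gq).
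\]
Both parts are smooth symbols. Since $\bar\kappa$ is constant on each product $O\times O'$ of orbits, its part of $Q^0$ is fixed by $\Pi$. Put
\[
N_{OO'}=\sum_{p\in O,\,q\in O'}\kappa'(p,q)|\hat u_p|^2|\hat u_q|^2.
\]
The rows and columns of $\kappa'$ sum to zero on $O\times O'$. If $O\ne O'$, it follows that $N_{OO'}$ is harmonic of degree two on each of the two blocks, and $\Pi N_{OO'}=0$. If $O=O'$, the Laplacian of $N_{OO}$ is a multiple of $\sum_{p\in O}\kappa'(p,p)|\hat u_p|^2$, and $\kappa'(p,p)$ is constant on $O$. So $N_{OO}-\Pi N_{OO}$ is harmonic of degree four.

Put $\mu=2\gamma_2(p)+2\gamma_2(q)$ and $\mu'=2\nu(|p|^2+|q|^2)$. In both cases,
\[
(\cS+\cV)N_{OO'}=-(\mu+\mu')(N_{OO'}-\Pi N_{OO'})-\mu'\,\Pi N_{OO'}.
\]
The form $\sum N_{OO'}/(\mu+\mu')$ satisfies~\eqref{eq:admissible}. So $\E(Q^0-\Pi Q^0)$ is negligible, up to the mean of $\sum_O\frac{\mu'}{\mu+\mu'}\Pi N_{OO}$. Using $\frac{\mu'}{\mu+\mu'}\le(\mu'/\mu)^{1/2}$, we bound this sum by
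\[
M^C\Big(\frac{\nu4^j}{L_j^A\omega_j}\Big)^{1/2}\Lambda_j\frac{\sigma_{j^*}^4}{\omega_j}\le M^CL_j^{-A/2}\Lambda_j\Big(4^j\nu\sigma_{j^*}^2+\frac{\sigma_{j^*}^6}{\omega_j^3}\Big).
\]
Its mean is negligible, because $\nu\E\sigma_{j^*}^2\le1$ and $4^j\le4^jU_0^3\le U_j^3$. Since $\Pi Q^\loc=\Pi Q^0$, the lemma follows.
\end{proof}

\subsection{The averaged transfer}

\begin{lemma}\label{lem:transfer}
Almost surely, $\displaystyle\sum_j\Pi Q_j\ge c\sum_j\frac{4^{-j}\alpha_j^4}{L_j^2\Theta_j}$.
\end{lemma}

\begin{proof}
Averaging $Q_j$ over independent rotations of the mode blocks leaves only paired terms. The result is $\sum_{p,q}\kappa_j(p,q)|\hat u_p|^2|\hat u_q|^2$, with $\kappa_j$ symmetric, even in each variable, and zero on collinear pairs. We compute $\kappa_j$ from fields supported on $\{\pm p,\pm q\}$, for which this average is $8\kappa_j(p,q)|\hat u_p|^2|\hat u_q|^2$. The nonlinearity of such a field is supported on $\pm(p+q)$ and $\pm(p-q)$, so only two triads contribute.

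Consider the triad $k+p+q=0$. Let $n$ be a unit normal to its plane, and let $D=n\cdot(p\times q)$. For $l\in\{k,p,q\}$ write $\hat u_l=i\zeta_l\,n\times l/|l|+\eta_ln$. The $\zeta_l$ evolve by the planar Euler equation and the $\eta_l$ are transported. Thus the Euler interaction within the triad is
\begin{equation}\label{eq:triadODE}
\partial_t\bar\zeta_k=D\,\frac{|q|^2-|p|^2}{|k||p||q|}\,\zeta_p\zeta_q,\qquad \partial_t\bar\eta_k=D\Big(\frac{\zeta_p\eta_q}{|p|}-\frac{\zeta_q\eta_p}{|q|}\Big),
\end{equation}
together with the cyclic permutations. The triad and its negative contribute to $T$ the amount
\[
2D\,\mathrm{Re}\sum_{\rm cyc}\Big[\frac{w_k(|q|^2-|p|^2)}{|k||p||q|}\,\zeta_k\zeta_p\zeta_q+(w_k-w_q)\frac{\zeta_p\eta_q\eta_k}{|p|}\Big].
\]
Substitute the time derivatives~\eqref{eq:triadODE} for $\zeta_k$ and $\eta_k$. Then average over $(\zeta_p,\eta_p)$ and $(\zeta_q,\eta_q)$, which are independent and uniform on spheres of $\C^2$. Since $D^2=|p|^2|q|^2\sin^2\phi$, the result is $\frac12\sin^2\phi\,J(k,p,q)|\hat u_p|^2|\hat u_q|^2$.

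Therefore $\kappa_j$ is given by~\eqref{eq:kappa}, with each triad multiplied by its dyadic cutoff. These cutoffs are nonnegative and sum to one over $j$. Since $|\sin\phi|\le|k|/\max(|p|,|q|)$, we have $\sin^2\phi\,|J|\le C(|p|^2+|q|^2)$. As $\|\nabla u\|<\infty$ almost surely, all the sums converge absolutely.

Put $E_O=\sum_{p\in O}|\hat u_p|^2$. For $p\in O$ and $q\in O'$ with $q\ne\pm p$, the fourth moments of the uniform measure on a sphere give
\[
\Pi\big(|\hat u_p|^2|\hat u_q|^2\big)=c_{OO'}\frac{E_OE_{O'}}{|O||O'|},\qquad c_{OO'}=1\ \ (O\ne O'),\qquad c_{OO}=\frac{|O|}{|O|+1}\ge\frac67.
\]
So $\sum_j\Pi Q_j=\sum_{O,O'}c_{OO'}E_OE_{O'}\cdot\frac1{48}\sum_g\kappa(p,gq)$, for any representatives $p\in O$ and $q\in O'$. By Lemma~\ref{lem:profile} and Proposition~\ref{prop:triad}, every term is nonnegative. The terms with $|p|,|q|\in[2^{j-1},2^{j+1}]$ give the $j$th term of the claimed bound, and these ranges have bounded overlap.
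\end{proof}

\begin{proof}[Proof of the estimates in Theorem~\ref{thm:reg}]
We have $\sum_j\E|\Pi Q_j|\le\sum_jL_j^C\Lambda_j\E\Sigma_j^{3/2}<\infty$, so sums and expectations may be exchanged. Combining~\eqref{eq:budget}--\eqref{eq:forcing} with Lemmas~\ref{lem:R}--\ref{lem:transfer},
\begin{equation}\label{eq:main}
\sum_jL_j^{-2}4^{-j}\,\E\frac{\alpha_j^4}{\Theta_j}\le C_*+\frac{C\cE}{\Gamma}.
\end{equation}
By~\eqref{eq:moments} and $\nu\E\|\nabla u\|^2=1$, we also have $\E\alpha_j^2\Theta_j\le CL_j^{2A}U_j^3+C4^j$. Put $\cE'=\sup_jL_j^{-2}\Lambda_j\E\alpha_j^3$. The inequality $(\E\alpha_j^3)^2\le\E[\alpha_j^4/\Theta_j]\,\E[\alpha_j^2\Theta_j]$ gives
\[
(\cE')^2\le C\,(C_*+\cE/\Gamma)(\cE+1).
\]
On the other hand, by~\eqref{eq:Sigma}, \eqref{eq:slow} and~\eqref{eq:moments},
\[
\mom{\Sigma_j}{3/2}\le1+\sum_i\min\big(1,2^{\frac32(j-i)}\big)\big(\mom{\alpha_i}{3}^2+L_i^{C-a}U_i^2\big)\le1+\big(C(\cE'/\cE)^{2/3}+\tfrac12\big)U_j^2.
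\]
Hence $\cE\le C(1+\cE')$. Since $C$ is absolute and $\Gamma$ is large, the two inequalities give $\cE\le C_*$. By~\eqref{eq:moments}, and since $L_j\geq2$, there is $b_0=b_0(a,A,\Gamma)$ with
\begin{equation}\label{eq:upper}
\mom{Z_j}{3}\le L_j^{b_0}2^{2j/3}.
\end{equation}
As $\beta_j\le Z_j$, this proves~\eqref{eq:reg}.
\end{proof}

\section{Kolmogorov lower bounds}\label{s:lower}

\begin{proof}[Proof of Theorem~\ref{thm:K41}]
Write $L=L(R)$. Let $b_1$ denote exponents that depend on $a,A,\Gamma$ but not on $b$. Choose $j\ge1$ with $2^{j-1}\le R<2^j$. By~\eqref{eq:upper}, the viscous term in~\eqref{eq:balance} is at most $4\nu\E\sigma_j^2\le\nu L^{b_1}R^{4/3}$. This is at most $\frac12$ if $b$ is large. Then~\eqref{eq:balance} and~\eqref{eq:CET} give $4^j\le C\mom{Z_j}{3}\mom{\sigma_j}{3}^2$. Using~\eqref{eq:upper} again,
\begin{equation}\label{eq:lower}
\mom{\sigma(R)}{3}\ge L^{-b_1}R^{2/3}.
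\end{equation}

Let $E_R$ be the sum in~\eqref{eq:spectrum}. Then
\[
\sigma(R)\le RE_R^{1/2}+\sigma(R/K)\mathbf 1_{R\ge K}+K^{-1}\sigma(KR).
\]
By~\eqref{eq:upper}, the last two terms have $L^3$ norm at most $L(KR)^{b_1}K^{-1/3}R^{2/3}$. Since $L(KR)\le(1+b)L$, this is less than half of the right side of~\eqref{eq:lower} when $b$ is large. The lower bound in~\eqref{eq:spectrum} follows. For the upper bound, put $r=\max(1,R/K)$. Then $E_R\le r^{-2}\sigma(r)^2$, so $\mom{E_R}{3/2}\le L^{b_1}K^{2/3}R^{-2/3}\le KR^{-2/3}$.

For $|y|\le1/R$ we have $\|\delta_yu\|_{L^\infty}\le C\sum_i\min(2^{-i},R^{-1})\beta_i$. By Plancherel's theorem, $\fint_{|y|\le1/R}\|\delta_yu\|^2\,dy\ge cR^{-2}\sigma(R)^2$. So the first part of~\eqref{eq:structure} follows from~\eqref{eq:upper} and~\eqref{eq:lower}. The second part follows from the same two bounds and Proposition~\ref{prop:flat} with $n=3$.
\end{proof}

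\section{The triad inequality}\label{s:triad}

We bound $\kappa(p,q)$ from below by a convex function of $\cos^2\phi$. The average of $\cos^2\phi$ over $\mathfrak G$ is exactly $\frac13$, so Jensen's inequality then applies. No equidistribution of lattice points is needed.

\begin{proof}[Proof of Proposition~\ref{prop:triad}]
Suppose first that $p,q$ are not collinear. Put
\begin{gather*}
r^2=|p|^2+|q|^2,\qquad P=|p|^2/r^2,\qquad P'=1-P,\qquad d=P-P'\in[0,1),\\
s=1-d^2=4PP',\qquad t=\cos^2\phi,\qquad x=\sqrt{st}.
\end{gather*}
The two values of $|k|^2$ in~\eqref{eq:kappa} are $r^2(1\pm x)$. Write their denominators as $(\theta_0\vartheta_\pm)^{-1}$, where $\theta_0^{-1}=\Theta(r)+\Theta(p)+\Theta(q)$. The hypotheses on $\Theta$ give $\Theta(p)+\Theta(q)\ge\Theta(r)$, and they place $\Theta(k)/\Theta(r)$ between $1$ and $1\pm x$. Hence
\begin{equation}\label{eq:vartheta}
\frac1{1+x/2}\le\vartheta_+\le1\le\vartheta_-\le\frac1{1-x/2}.
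\end{equation}

\emph{Step 1: a formula for $J$.} Adding a constant to $w$ does not change $J$. For $l\in\{k,p,q\}$,
\[
2L(r)^2\big(w_l+1/L(r)\big)=\frac{L(r)}{L(l)}\log\frac{|l|^2}{r^2}.
\]
Put $z=\frac{L(r)}{L(p)}\log\frac1P$ and $z'=\frac{L(r)}{L(q)}\log\frac1{P'}$. For $|k|^2=r^2(1+y)$, expanding gives
\begin{equation}\label{eq:Jformula}
\frac{2L(r)^2}{r^2}J=J_0+\log(1+y)+\frac{d^2\log(1+y)-hy}{1+y}-\Big(1+\frac{d^2}{1+y}\Big)\frac{\log^2(1+y)}{2L(k)},
\end{equation}
where $J_0=2P^2z+2P'^2z'$ and $h=d(Pz'-P'z)$.

We have $L(q)\le L(p)\le L(r)$ and $\log\frac1P\ge\frac{2P'}{1+P}$, and likewise with $P,P'$ exchanged. Therefore
\begin{align*}
J_0&\ge4PP'\Big(\frac P{1+P}+\frac{P'}{1+P'}\Big)=s\,\frac{4+2s}{8+s}\ge s\Big(\frac12+\frac s6\Big),\\
h&\ge d\Big(P\log\frac1{P'}-P'\log\frac1P\Big)=d\Big(\artanh d+\frac d2\log\frac4s\Big)\ge(1+\log2)\,d^2.
\end{align*}

\emph{Step 2: the four terms.} For a function $f(y)$ write
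\[
\{f\}=\frac{1-t}{2s}\big(\vartheta_+f(x)+\vartheta_-f(-x)\big).
\]
Then $\kappa(p,q)$ equals $\theta_0r^2s/(16L(r)^2)$ times $\{\cdot\}$ of the right side of~\eqref{eq:Jformula}. We treat the four terms in order, using~\eqref{eq:vartheta} and $1-t\le1-x^2$.

Since $\frac12(\vartheta_++\vartheta_-)\ge1-\frac x4$ and $x\le\frac{s+t}2$,
\begin{equation}\label{eq:term1}
\{J_0\}\ge(1-t)\Big(\frac12+\frac s6\Big)\Big(1-\frac x4\Big)\ge(1-t)\Big(\frac12+\frac{s-t}{16}\Big).
\end{equation}

Next,
\[
\frac12\Big(\frac{\log(1+x)}{1+x/2}+\frac{\log(1-x)}{1-x/2}\Big)=-\frac{x^2}{1-x^2/4}\sum_{n\ge1}\Big(\frac1{2n}+\frac1{4n-2}\Big)x^{2n-2}\ge-x^2\Big(1+\frac23\,\frac{x^2}{1-x^2}\Big).
\]
Indeed, the coefficients in the sum are $1$ and then at most $\frac5{12}$. After division by $1-x^2/4$ they are $1$ and then at most $\frac23$. Hence
\begin{equation}\label{eq:term2}
\{\log(1+y)\}\ge-t(1-t)-\tfrac23st^2.
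\end{equation}

Let $f(y)$ be the third term of~\eqref{eq:Jformula}. Since $h\ge\frac32d^2$,
\[
\frac{f(x)+f(-x)}2=\frac1{1-x^2}\Big(hx^2-d^2\sum_{n\ge1}\Big(\frac1{2n}+\frac1{2n-1}\Big)x^{2n}\Big)\ge-\frac7{12}\,\frac{d^2x^4}{(1-x^2)^2}.
\]
We have $f(x)\le0$, so $\vartheta_+f(x)\ge f(x)$. Comparing power series,
\[
-\log(1-x)-\frac{x^3}{5(1-x)}\le x+\frac{x^2}2+\frac{2x^3}{15}+\frac{x^4}{20}\le(1+\log2)\,x.
\]
It follows that $f(-x)\ge-\frac{d^2x^3}{5(1-x)^2}$. As $0\le\vartheta_--1\le\frac x{2-x}$, we get
\[
\tfrac12(\vartheta_--1)f(-x)\ge-\frac{(1+x)^2}{10(2-x)}\,\frac{d^2x^4}{(1-x^2)^2}\ge-\frac25\,\frac{d^2x^4}{(1-x^2)^2}.
\]
Now $\frac7{12}+\frac25<1$ and $1-st=(1-s)+s(1-t)$. So
\begin{equation}\label{eq:term3}
\{f\}\ge-t^2\,\frac{(1-s)\,s(1-t)}{(1-st)^2}\ge-\frac{t^2}4.
\end{equation}

For the last term, we use $\max(d^2,1-t)\le1-x^2\le2(1+y)$, together with $\log^2(1+y)\le\frac{y^2}{1+y}$, $\vartheta_\pm\le2$ and $L(k)\ge\Gamma$. Its contribution is at least $-6/\Gamma\ge-\frac1{54}$.

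\emph{Step 3: averaging.} Adding this to~\eqref{eq:term1}--\eqref{eq:term3},
\[
\kappa(p,q)\ge\frac{\theta_0r^2s}{16L(r)^2}\Big(\Xi(t)-\frac1{54}\Big),\qquad\Xi(t)=(1-t)\Big(\frac12+\frac{s-t}{16}-t\Big)-\Big(\frac{2s}3+\frac14\Big)t^2.
\]
This also holds for collinear $p,q$, because $\Xi(1)<0$. The coefficient of $t^2$ in $\Xi$ is at least $\frac{17}{16}-\frac{11}{12}>0$, so $\Xi$ is convex. Replacing $q$ by $gq$ changes only $t$. The average of $t$ is $\frac13$, since $\frac1{48}\sum_ggq\otimes gq=\frac13|q|^2I$. Finally,
\[
\Xi\Big(\frac13\Big)=\frac5{72}-\frac{7s}{216}\ge\frac1{27}.
\]
We conclude using $r^2s\ge2|q|^2$, $\theta_0^{-1}\le4\Theta(p)$ and $L(r)\le2L(p)$.
\end{proof}

\section{Existence of stationary solutions}\label{s:exist}

Fix $\nu>0$. We approximate twice, in a way that preserves the transport structure used in Section~\ref{s:flat}.

\begin{proof}[Proof of existence in Theorem~\ref{thm:reg}]
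\emph{Step 1: Galerkin systems.} Replace the nonlinearity by $\PP(u^N\cdot\nabla u)$, where $u^N=\rho(2^{-N}D)u$. Then project onto $\{|k|\le n\}$, which is a union of blocks. Only finitely many values of $\omega$ enter. The generator maps $C_c^\infty$ into $C_c$ and satisfies the positive maximum principle. Its martingale problem therefore has a solution, up to a possible explosion~\cite[Theorem 4.5.4]{EK86}.

The nonlinearity and the noise preserve $\|u\|$. So It\^o's formula bounds all moments of $\|u\|$, uniformly in time, $n$ and $N$. The noise also preserves each $H^s$ norm, and $|\cA\|u\|_{H^s}^2|\le C_{N,s}\|u\|\,\|u\|_{H^s}^2$. By interpolation with the viscous term, all moments of $\|u\|_{H^s}$ are bounded, uniformly in time and $n$. By~\eqref{eq:omega}, so are all moments of each $\omega(r)$. In particular there is no explosion.

Each Fourier coefficient is a semimartingale with drift and quadratic variation rates bounded in $L^{3/2}$. Aldous's criterion thus gives tightness. Averaging over time shifts yields a stationary solution of each Galerkin system. Letting $n\to\infty$ yields a stationary solution of the mollified equation, with all moments of all Sobolev norms finite.

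\emph{Step 2: a bound uniform in $N$.} Section~\ref{s:flat} applies to the mollified equation with the same constants. One uses $\cB_v(u^N,u)$ in place of $\cB_v(u,u)$, and $\|\delta_yu^N\|_{L^p}\le C\|\delta_yu\|_{L^p}$. It\^o's formula for $\|u\|^3$ gives $\E\|u\|\,\|\nabla u\|^2\le C_\nu$, so $\E\alpha_i^3\le C_\nu2^i$. Put $y=\sup_j2^{-2j/3}\mom{\Sigma_j}{3/2}$, which is finite. By Proposition~\ref{prop:flat},
\[
\mom{\Sigma_j}{3/2}\le1+\sum_i\min\big(1,2^{\frac32(j-i)}\big)\big(C_\nu+L_i^{C-a}y\big)2^{2i/3}.
\]
Hence $y\le C_\nu$. Using Proposition~\ref{prop:flat} once more, $\E\|\Delta_ju\|_{L^\infty}^3\le C_\nu L_j^C4^{-j}$. So $\E\|u\|_{C^{3/5}}^3$ and each $\E\omega(r)^3$ are bounded uniformly in $N$.

\emph{Step 3: the limit.} The Fourier coefficients and the functions $\omega(r)$ are again tight. Pass to a subsequence and use Skorokhod's representation. The bound in $C^{3/5}$ upgrades convergence of the coefficients to convergence of $u$ in $L^2_{\rm loc}(\R;C^{1/2})$, in probability. So the nonlinearity and $\Sigma$ converge, and~\eqref{eq:omega} passes to the limit.

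For compactly supported $\Psi$, the drift $\cL\Psi$ is bounded in $L^{3/2}$. The martingale property therefore passes to the limit as well. It extends to all test functions by truncation, using the moments of $\|u\|$. The limit is a stationary solution in the sense of Definition~\ref{def:sol}.
\end{proof}

\end{document}
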